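# Surfaces in metric manifolds: isoperimetric inequalities and duality of moduli in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a deformation theorem of Federer–Fleming type on Ahlfors regular, linearly locally contractible metric manifolds. In every dimension it yields Euclidean isoperimetric inequalities, Semmes pencils of surfaces, and the equality of integral current homology and singular homology. We deduce a two-sided duality between the moduli of $k$-dimensional and $(n-k)$-dimensional surfaces, with constant $\binom nk$, and the quasisymmetric invariance of the conformal modulus of a homology class. The duality uses cycles with multiplicity. We show that the version for generators of homology, asked about by Lohvansuu, fails for Euclidean cubes whenever $2\le k\le n-2$.

## 1. Introduction

Throughout, $X$ is a metric space homeomorphic to a closed, connected, oriented smooth $n$-manifold $M$, with $n\ge2$ and $\operatorname{diam}X=1$. We assume that $X$ is Ahlfors $n$-regular and *linearly locally contractible*: every ball $B(x,r)$ with $r<1/\Lambda$ is contractible in $B(x,\Lambda r)$. Constants $C,c>0$ depend only on $n$, $\Lambda$ and the regularity constant, unless stated otherwise. Such spaces need not have bi-Lipschitz or quasisymmetric charts [S2].

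### Previous results

Curves and hypersurfaces in $X$ are well understood. Semmes [S1] proved the $1$-Poincaré inequality, which is equivalent to the existence of pencils of curves [FO, DEKS]. Basso, Marti and Wenger [BMW] proved the relative isoperimetric inequality in codimension one. They also proved the following result, which we use.

> **[BMW, Theorem 1.1 and Corollary 1.2].** The space $X$ is $n$-rectifiable. It carries an integral $n$-cycle $T$ with $\psi_\#T=\deg(\psi)[\![M]\!]$ for every Lipschitz $\psi\colon X\to M$. The mass measure $\mu:=\|T\|$ is comparable to $\mathcal H^n$.

Marti [Ma] compared current homology with singular homology in degrees $1$ and $n-1$. He showed that they agree in degree $1$ if a one-dimensional isoperimetric inequality is assumed. The metric deformation theorem of [BWY] likewise assumes isoperimetric inequalities or Lipschitz connectivity.

Duality between the moduli of curves and hypersurfaces goes back to Gehring [Ge] and Ziemer [Zi]. Metric versions appear in [LR, JL, EP]. Freedman and He [FH] treated solid tori, and Lohvansuu [L1] extended their result to metric spaces.

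In higher codimension, duality is known for differential forms on Riemannian and Lipschitz Riemannian manifolds [FH, KP]. For moduli of surfaces only the upper bound was known, even in $\mathbb R^n$ [L2, KP]. Motivated by parametrization problems in higher dimensions, Lohvansuu asked for the lower bound [L2, Question 4.1].

### New results

Currents are those of Ambrosio and Kirchheim [AK]. The topological class $[S]$ of a cycle is defined in Section 2.

**Theorem A.**

1. *For every open $U\subset X$ and every $k$, the map $S\mapsto[S]$ is an isomorphism from the $k$-th homology group of compactly supported integral currents in $U$ onto $H_k(U;\mathbb Z)$.*
2. *If $1\le k\le n-1$, every integral $k$-cycle $S$ with $\mathbf M(S)\le c$ bounds an integral current $W$ with $\mathbf M(W)\le C\,\mathbf M(S)^{(k+1)/k}$.*
3. *Let $0\le k\le n-1$ and $r\le c$. Let $S$ be an integral $k$-cycle supported in $B(x,r)$, with $S(1)=0$ if $k=0$. There is a random integral current $W$, supported in $B(x,Cr)$, such that $\partial W=S$ and*
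$$\mathbb E\|W\|\le C\Big(\int d(\cdot,y)^{1-n}\,d\|S\|(y)\Big)\mu .$$

For $k=0$, part 3 is the pencil of curves joining two points.

For a family $\Gamma$ of currents in $U$, let $\operatorname{Mod}_p\Gamma=\inf\int_U\rho^p\,d\mu$. The infimum is over Borel functions $\rho\colon U\to[0,\infty]$ with $\int\rho\,d\|S\|\ge1$ for all $S\in\Gamma$. A *real cycle* in $U$ is a locally finite real linear combination of compactly supported integral currents that has no boundary in $U$. For $\alpha\in H^k(U;\mathbb R)$, define two families:

- $\Gamma(\alpha)$ consists of the currents $S/\langle\alpha,[S]\rangle$, where $S$ is a compactly supported integral $k$-cycle in $U$ with $\langle\alpha,[S]\rangle\neq0$.
- $\Gamma^*(\alpha)$ consists of the real $(n-k)$-cycles in $U$ that are Poincaré dual to $\alpha$.

**Theorem B.** *Let $U\subset X$ be open, $1\le k\le n-1$, $0\ne\alpha\in H^k(U;\mathbb R)$, $1<p<\infty$ and $q=p/(p-1)$. Either $\operatorname{Mod}_p\Gamma(\alpha)=\infty$ and $\operatorname{Mod}_q\Gamma^*(\alpha)=0$, or both are positive and finite and*
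$$\binom nk^{-1}\le\big(\operatorname{Mod}_p\Gamma(\alpha)\big)^{1/p}\big(\operatorname{Mod}_q\Gamma^*(\alpha)\big)^{1/q}\le\binom nk .$$

The constants do not depend on $X$, and no regularity of $U$ is required. When $U$ is a solid torus and $k=1$, the first modulus plays the role of the degree-one capacity of [FH, L1]. The hypotheses of [L1] differ from ours: they allow doubling spaces with a Poincaré inequality that are not manifolds.

The lower bound must decay with the dimension. On $\mathbb{CP}^m$, let $\alpha$ be the $j$-th power of the Kähler class, normalized so that lines have area $1$. By Wirtinger's inequality the constants $j!$ and $(m-j)!$ are admissible for the two families. The volume is $1/m!$, so the product is at most $\binom mj^{-1}$.

The next result addresses, for homology classes, a question raised in [KP]. Let $\Gamma_a$ be the family of compactly supported integral cycles representing $a\in H_k(U;\mathbb Z)$.

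**Theorem C.** *Let $f\colon X\to X'$ be a quasisymmetric homeomorphism between two spaces as above, let $U\subset X$ be open, and let $1\le k\le n-1$. For $a\in H_k(U;\mathbb Z)$ and $\alpha\in H^k(fU;\mathbb R)$,*
$$\operatorname{Mod}_{n/k}\Gamma_a\asymp\operatorname{Mod}_{n/k}\Gamma_{f_*a},\qquad \operatorname{Mod}_{n/k}\Gamma(f^*\alpha)\asymp\operatorname{Mod}_{n/k}\Gamma(\alpha).$$
*The constants depend only on the data of $X$ and $X'$ and the distortion function of $f$.*

Finally, we recall Lohvansuu's question. Let $(Q,A,B)$ be the image of $(I^k\times I^{n-k},\ \partial I^k\times I^{n-k},\ I^k\times\partial I^{n-k})$ under a bi-Lipschitz homeomorphism of $\mathbb R^n$. Let $\Gamma_A$ and $\Gamma_B$ consist of the images of Lipschitz relative cycles, in $Q\setminus B$ and $Q\setminus A$ respectively, that generate $H_k(Q,A)$ and $H_{n-k}(Q,B)$. Let $\Gamma_A^*\supset\Gamma_B$ consist of the $(n-k)$-rectifiable subsets of $Q\setminus A$ that meet every homologically nontrivial Lipschitz $k$-cycle of $(Q,A)$. Write $\operatorname{mod}$ for the modulus of the Hausdorff measures on these sets.

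The question is whether $(\operatorname{mod}_p\Gamma_A)^{1/p}(\operatorname{mod}_q\Gamma_B)^{1/q}\ge1$, or at least whether this holds with $\Gamma_A^*$ in place of $\Gamma_B$. Both versions fail, even up to a constant.

**Theorem D.** *If $2\le k\le n-2$, $1<p<\infty$ and $\delta>0$, there is such a cube with $\operatorname{mod}_p\Gamma_A<\delta$ and $\operatorname{mod}_q\Gamma_B\le\operatorname{mod}_q\Gamma_A^*<\delta$.*

### Method

We have no Lipschitz simplices in $X$ at our disposal. We replace them by cutting $(0,2)\times T$ along a random Voronoi decomposition and assembling the faces by Poincaré duality with bounded coefficients.

Several ingredients have precedents: averaging in the deformation theorem [FF], random partitions [LN], chain maps from multiscale nerves [BWY], and the comparison of real cycles with multiples of integral cycles [Fe]. Theorem C uses discretization in the spirit of [Ty]. Theorem D is related to the twisted torus of [FH] and to systolic freedom [BK].

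## 2. Preliminaries

**Slices** [AK, Section 5]. Let $Z$ be a normal current and $\pi$ a Lipschitz map to $\mathbb R^m$. For almost every $y$, the slice $\langle Z,\pi,y\rangle$ is normal, is integral if $Z$ is, and is carried by $\pi^{-1}(y)$. Moreover,
$$\int\langle Z,\pi,y\rangle\, w(y)\,dy=Z\llcorner(w\circ\pi)\,d\pi,\qquad \int\|\langle Z,\pi,y\rangle\|\,dy\le\prod_i\operatorname{Lip}(\pi_i)\,\|Z\|.\tag{2.1}$$
Slices commute with push-forwards and can be iterated. An invertible linear change of $(\pi,y)$ multiplies them by the sign of its determinant. For almost all $y$ and $b$,
$$\partial\langle Z,\pi,y\rangle=(-1)^m\langle\partial Z,\pi,y\rangle,\qquad \partial(Z\llcorner\{g<b\})=(\partial Z)\llcorner\{g<b\}+\langle Z,g,b\rangle.\tag{2.2}$$

**Products** [We]. The product with an interval is defined by
$$([a,b]\times Z)(f_0\,df_1\cdots df_{j+1})=\sum_i(-1)^{i+1}\int_a^bZ\big(f_0\,\partial_tf_i\;df_1\cdots\widehat{df_i}\cdots df_{j+1}\big)\,dt.$$
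It is normal, and integral if $Z$ is. Its boundary is $\{b\}\times Z-\{a\}\times Z-[a,b]\times\partial Z$.

All random currents below arise by slicing, restriction, products, push-forward and countable sums. They therefore depend measurably on all parameters.

**Forms.** A *Lipschitz form* in an open set $U$ is a locally finite sum of terms $f_0\,df_1\wedge\dots\wedge df_j$, with the $f_i$ Lipschitz and $f_0$ compactly supported in $U$. It is *closed* if it vanishes on the boundary of every compactly supported normal current in $U$. We write $\int\theta\wedge\kappa=T(\theta\wedge\kappa)=(T\llcorner\theta)(\kappa)$. The current $T\llcorner\theta$ is locally normal, and it is a cycle if $\theta$ is closed.

**Homology classes.** On a smooth manifold or a locally finite polyhedron, compactly supported integral currents compute singular homology, and locally finite ones compute Borel–Moore homology. Normal currents do the same with real coefficients [FF].

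Fix an orientation-preserving homeomorphism $h\colon X\to M$. Choose a locally Lipschitz map $\psi\colon U\to h(U)$ properly homotopic to $h$. For a cycle $S$ of any of these types, put $[S]=h_*^{-1}[\psi_\#S]$.

Maps and homotopies into manifolds and polyhedra can be approximated by locally Lipschitz ones. Hence $[S]$ is independent of $\psi$, and
$$[\chi_\#S]=\chi_*[S]\tag{2.3}$$
for every proper locally Lipschitz map $\chi$ from $U$ to a polyhedron. Indeed, $\chi$ is properly homotopic to $\chi'\circ\psi$, where $\chi'$ is a locally Lipschitz approximation of $\chi\circ h^{-1}$.

By [BMW], $T$ represents the fundamental class of $X$, and by restriction that of $U$. Likewise $T_Y=(0,2)\times T$ represents the fundamental class of $Y=X\times(0,2)$.

Given $\alpha\in H^k(U;\mathbb R)$, let $\omega_0$ be the pull-back by $\psi$ of a smooth closed form representing it. Then $S(\omega_0)=\langle\alpha,[S]\rangle$ for compactly supported cycles $S$, and $T\llcorner\omega_0$ represents the Poincaré dual of $\alpha$.

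## 3. Random cap products

Give $Y=X\times(0,2)$ the maximum metric, and put $r(x,t)=\varepsilon\min(t,2-t)$. The small number $\varepsilon$ is fixed in Section 4. Until then, constants do not depend on it.

Let $V\subset Y$ be a maximal set with $d(v,w)\ge\min(r(v),r(w))$ for distinct $v,w\in V$. Write $v=(x_v,t_v)$ and $r_v=r(v)$. For any given $L$ and all small $\varepsilon$, the ball $B(v,Lr_v)$ has these properties:

- it is relatively compact in $Y$, and $r_v/2\le r\le2r_v$ on it;
- it contains at most $C(L)$ points of $V$;
- it is contractible in $B(v,\Lambda Lr_v)$.

We use this for finitely many values of $L$, which depend only on the data.

Let $K_\lambda$ be the simplicial complex of finite sets $\sigma\subset V$ with $\operatorname{diam}\sigma\le\lambda\min_{v\in\sigma}r_v$. Put $K=K_8$. In estimates involving a simplex $\sigma$, the letter $v$ denotes any of its vertices.

Fix a smooth $\beta\colon\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $(-2,2)$. Set
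$$\varphi_v(x,t)=\beta\big(d(x,x_v)/r_v\big)\,\beta\big((t-t_v)/r_v\big).$$
Then $\varphi_v$ is $C/r_v$-Lipschitz and supported in $B(v,2r_v)$, and $\max_v\varphi_v=1$ everywhere. The functions $\varphi_v/\sum_w\varphi_w$ define a proper locally Lipschitz map $\bar\varphi\colon Y\to|K|$.

Let $(\xi_v)_{v\in V}$ be independent random variables with a common smooth density $\vartheta$ supported in $(0,\frac12)$. For a compactly supported normal $j$-current $Z$ in $Y$ and a tuple $\sigma=(v_0,\dots,v_m)$ of distinct vertices with $m\le j$, define
$$Z_\sigma=\big\langle Z,\ \pi_\sigma,\ (\xi_{v_0}-\xi_{v_i})_{i=1}^m\big\rangle\llcorner\{\varphi_w+\xi_w<\varphi_{v_0}+\xi_{v_0}\text{ for all }w\notin\sigma\},$$
where $\pi_\sigma=(\varphi_{v_i}-\varphi_{v_0})_{i=1}^m$. For an $m$-cochain $a$ on $K$, put $Z\frown a=\sum_\sigma a(\sigma)Z_\sigma$, using one orientation of each simplex.

**Lemma 3.1.** *Almost surely, $Z_\sigma$ is normal, is integral if $Z$ is, is alternating in $\sigma$, and is supported in $\bigcap_{v\in\sigma}\{\varphi_v\ge\frac12\}$. Also $\sum_vZ_v=Z$, and for $m<j$,*
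$$\partial(Z\frown a)=(-1)^m\big(\partial Z\frown a-Z\frown\delta a\big).\tag{3.1}$$
*There are forms $\Omega_\sigma=w_\sigma\,d\pi_\sigma$, with $w_\sigma$ Lipschitz, bounded by $C$ and supported in the same intersection, such that*
$$\mathbb E Z_\sigma=Z\llcorner\Omega_\sigma,\qquad \mathbb E\|Z_\sigma\|\le Cr_v^{-m}\,\|Z\|\llcorner B(v,2r_v).\tag{3.2}$$

*Proof.* We have $\max_w(\varphi_w+\xi_w)>1$ everywhere. Therefore only the finitely many $w$ for which $\varphi_w$ does not vanish on $\operatorname{spt}Z$ impose a condition. The corresponding differences $\xi_{v_0}-\xi_w$ have a joint density, so the slicing facts apply almost surely. In particular, ties are $\|Z\|$-null and $\sum_vZ_v=Z$.

The current $Z_\sigma$ is carried by the set where exactly the vertices of $\sigma$ attain the maximum. There $\varphi_v\ge\frac12$ for $v\in\sigma$. Permuting the vertices changes $\pi_\sigma$ by a linear map whose determinant is the sign of the permutation. Thus $Z_\sigma$ is alternating.

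Applying (2.2) once for each $w$ gives
$$\partial Z_\sigma=(-1)^m(\partial Z)_\sigma+\sum_wZ_{(\sigma,w)}.$$
The cochain $\sigma^*$ dual to $\sigma$ satisfies $\delta\sigma^*=(-1)^{m+1}\sum_w(\sigma,w)^*$. This proves (3.1).

The slicing level has a bounded density, so (2.1) gives the mass bound. Now condition on $\xi_{v_0}$ and on all $\xi_w$ with $w\notin\sigma$, and apply (2.1). This gives the formula for the expectation, with
$$w_\sigma=\int_{\mathbb R}\prod_{v\in\sigma}\vartheta(\ell-\varphi_v)\prod_{w\notin\sigma}\Theta(\ell-\varphi_w)\,d\ell,$$
where $\Theta$ is the distribution function of $\vartheta$. The integrand vanishes unless $\ell>1$, and then the factors $\Theta(\ell-\varphi_w)$ with $\varphi_w=0$ equal $1$. The stated properties of $w_\sigma$ follow. ∎

The construction is linear and local in $Z$, so it extends to locally finite currents. For a $j$-current define the simplicial chains
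$$PZ=\sum_{\dim\sigma=j}Z_\sigma(1)\,\sigma,\qquad \bar PZ=\mathbb E\,PZ=\sum_{\dim\sigma=j}Z(\Omega_\sigma)\,\sigma.$$
Evaluating (3.1) on the constant function $1$ shows that $P$ and $\bar P$ commute with $\partial$. If $Z$ is integral, then $PZ$ has integer coefficients.

**Lemma 3.2.** *If $Z$ is a cycle, then $\bar PZ$, and almost surely $PZ$, are homologous to $\bar\varphi_\#Z$ in every subcomplex containing $\bar\varphi(\operatorname{spt}Z)$. For $PZ$ this holds over $\mathbb Z$ if $Z$ is integral.*

*Proof.* Let $z_v$ be the barycentric coordinates on $|K|$. Then $\varphi_v=(z_v/\max_wz_w)\circ\bar\varphi$. Performing the construction on $|K|$ with the functions $z_v/\max_wz_w$ gives a chain map $P^K$. It preserves subcomplexes, and $P=P^K\bar\varphi_\#$.

For a simplex $\sigma$, the chain $P^K[\![\sigma]\!]$ is a multiple of $\sigma$. Taking boundaries and using induction on the dimension, it equals $\sigma$. Write $\bar\varphi_\#Z=z+\partial W$ in the given subcomplex, with $z$ simplicial. Then $PZ=z+\partial P^KW$. Taking expectations gives the claim for $\bar P$. ∎

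## 4. Poincaré duality with bounded coefficients

In this section cochains have integer coefficients. A cochain is *supported in* a ball if it vanishes on all simplices with no vertex in that ball.

For a finitely supported $(n+1)$-cocycle $a$ on $K_\lambda$, $\lambda\ge8$, put $\deg a=\langle\bar\varphi^*a,[Y]\rangle$. Lemma 3.2, (2.3) and (3.2) give
$$\deg a=(T_Y\frown a)(1)\ \text{ almost surely},\qquad |\deg a|\le C\sum_\sigma|a(\sigma)|.\tag{4.1}$$
The inequality uses $\|T_Y\|(B(v,2r_v))\le Cr_v^{n+1}$.

**Proposition 4.1.** *If $\varepsilon$ is small, there are homomorphisms $D\colon C_j(K)\to C^{n+1-j}(K)$, $0\le j\le n+1$, with the following properties. The cochain $D\sigma$ is bounded by $C$ and supported in $B(v,Cr_v)$. For vertices, $Dv$ is a cocycle of degree $1$. For $j\ge1$,*
$$(-1)^{n-j}\,\delta D\sigma=D\partial\sigma .$$

*Proof.* There are only finitely many integer linear systems of bounded size with bounded entries. So a solvable system of this kind has a bounded integer solution, and the solution lattice of a homogeneous one has a bounded basis. We call this the *finiteness principle*.

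Fix $\lambda\ge8$. The complex $K_\lambda$ has bounded dimension. By local contractibility and induction on skeleta, there is a continuous map $g\colon|K_\lambda|\to Y$ that fixes the vertices and satisfies $g(\sigma)\subset B(v,C(\lambda)r_v)$.

The same induction, over a fine triangulation of $Y$, gives a homotopy from $g\bar\varphi$ to the identity that moves each point $y$ by at most $C(\lambda)r(y)$. This homotopy is proper.

There is also $\lambda'\ge\lambda$, depending only on $\lambda$ and the data, such that $\sigma\cup\bar\varphi g(\sigma)$ always lies in a simplex of $K_{\lambda'}$. Thus $\bar\varphi g$ is linearly homotopic in $K_{\lambda'}$ to the inclusion.

Write $K_\lambda^L$ for the subcomplex spanned by the vertices outside $B(v,Lr_v)$.

*Step 1. For each $v$ there is an $(n+1)$-cocycle of degree $1$ on $K_\lambda$, bounded by $C(\lambda)$ and supported in $B(v,C(\lambda)r_v)$.*

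For $L$ large in terms of $\lambda$, the set $g(K_\lambda^L)$ misses $v$. Pull back the orientation class in $H^{n+1}(Y,Y\setminus\{v\})$ by $g$. This gives a cocycle that vanishes on $K_\lambda^L$. It has degree $1$, since $g\bar\varphi$ is properly homotopic to the identity.

The lattice of cocycles vanishing on $K_\lambda^L$ has a bounded basis. The degrees of the basis elements are bounded by (4.1), and we have just shown that their greatest common divisor is $1$. Hence a bounded integer combination of them has degree $1$.

*Step 2. Let $a$ be an $m$-cocycle on $K_{\lambda'}$ supported in $B(v,Lr_v)$, where $1\le m\le n+1$. If $m=n+1$, assume $\deg a=0$. Then $a|_{K_\lambda}=\delta b$, with $b$ supported in $B(v,L'r_v)$ for some $L'=L'(\lambda,L)$, and bounded in terms of $\lambda$, $L$ and $\max|a|$.*

The class $\bar\varphi^*a$ lies in $H^m(Y,Y\setminus\bar B(v,(L+4)r_v))$. Let $O=B(v,(L+5)r_v)$ and $O'=B(v,\Lambda(L+5)r_v)$. Poincaré duality identifies $H_c^m(O)\to H_c^m(O')$ with $H_{n+1-m}(O)\to H_{n+1-m}(O')$, which vanishes on reduced homology. Hence $\bar\varphi^*a$ is zero in $H^m(Y,Y\setminus\overline{O'})$.

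For $L'$ large, $g$ maps $K_\lambda^{L'}$ into $Y\setminus\overline{O'}$, and the linear homotopy maps $K_\lambda^{L'}$ into $K_{\lambda'}^L$. Therefore
$$[a|_{K_\lambda}]=g^*\bar\varphi^*[a]=0\quad\text{in }H^m(K_\lambda,K_\lambda^{L'}).$$
So $\delta b=a|_{K_\lambda}$ has a solution with the required support. The finiteness principle gives a bounded one.

*Step 3.* Put $\lambda_{n+1}=8$ and $\lambda_{j-1}=\lambda_j'$. For a $j$-simplex $\sigma$ of $K$, we define $D\sigma$ as a cochain on $K_{\lambda_j}$. Step 1 does this for $j=0$. For $j\ge1$, the cochain $D\partial\sigma$ is a cocycle on $K_{\lambda_{j-1}}$, of degree $0$ when $j=1$. Step 2 then provides $D\sigma$. Finally, restrict all cochains to $K$. ∎

Let $\operatorname{pr}\colon Y\to X$ be the projection. Using an **independent copy** $\xi'$ of the random variables, define
$$\Phi\sigma=\operatorname{pr}_\#(T_Y\frown D\sigma).$$
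By (3.1) and (4.1), $\Phi$ is almost surely a chain map into the integral currents of $X$, and $(\Phi v)(1)=1$ for vertices. For a $j$-simplex $\sigma$, (3.2) gives
$$\operatorname{spt}\Phi\sigma\subset B(x_v,C_0r_v),\qquad \mathbb E\|\Phi\sigma\|\le Cr_v^{\,j-n}\,\mu\llcorner B(x_v,C_0r_v).\tag{4.2}$$

Now fix $\varepsilon$, small enough for all of the above and with $(C_0+2)\varepsilon\le\frac14$. From here on constants may depend on $\varepsilon$. Thus $r_v\asymp t_v$ whenever $t_v\le1$.

## 5. The deformation theorem

Let $Z$ be a normal current of dimension at most $n+1$, with compact support in $X\times(0,\frac12]$. By independence, (3.2) and (4.2),
$$\mathbb E\|\Phi PZ\|\le\sum_\sigma\mathbb E|Z_\sigma(1)|\;\mathbb E\|\Phi\sigma\|\le C\Big(\int_{\{d(\cdot,y)\le t\}}t^{-n}\,d\|Z\|(y,t)\Big)\mu.\tag{5.1}$$
The same bound holds for $\Phi\bar PZ$.

A *gauge* for an open set $U$ is a $\frac14$-Lipschitz function $s\colon X\to[0,\frac12]$ with $U=\{s>0\}$. There are gauges below any given positive continuous function on $U$. For $0<u\le1$ put $\gamma_u(x)=(x,us(x))$, and let $\gamma=\gamma_1$. Define
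$$R_u=\Phi P\gamma_{u\#},\qquad R=R_1,\qquad \bar R=\Phi\bar P\gamma_\#.$$
For a measure $\nu$ on $U$, write
$$\mathcal A\nu(x)=\int_{\{d(x,y)\le s(y)\}}s(y)^{-n}\,d\nu(y),\qquad \mathcal I\nu(x)=\int_{\{d(x,y)\le s(y)\}}d(x,y)^{1-n}\,d\nu(y).$$

**Theorem 5.1.** *There is a random linear operator $H$ such that, for every compactly supported normal $k$-current $S$ in $U$ with $k\le n$, almost surely*
$$RS=S+\partial HS+H\partial S.\tag{5.2}$$
*The currents $RS$ and $HS$ are normal, and integral if $S$ is. They are supported in $\bigcup_{y\in\operatorname{spt}S}\bar B(y,s(y))\subset U$. Moreover,*
$$\mathbb E\|RS\|,\ \mathbb E\|\bar RS\|\le C\,(\mathcal A\|S\|)\,\mu,\qquad \mathbb E\|HS\|\le C\,(\mathcal I\|S\|)\,\mu.\tag{5.3}$$

We first show that $R_uS$ converges to $S$.

**Lemma 5.2.** *For $\omega=f_0\,df_1\wedge\dots\wedge df_k$ with all $f_i$ Lipschitz,*
$$\mathbb E|R_uS(\omega)-S(\omega)|\le C_\omega\,u\,\big(\mathbf M(S)+\mathbf M(\partial S)\big).$$

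*Proof.* Let $F=(f_0,\dots,f_k)$, regarded also as a map on $Y$. Let $Z=\gamma_{u\#}S$. Constants in this proof may depend on $F$.

Work in the complex of normal currents in $\mathbb R^{k+1}$, augmented by $\partial W=W(1)\in\mathbb R$ in degree $0$. The cone $\mathsf C_v$ with vertex $F(x_v)$ satisfies $\partial\mathsf C_v+\mathsf C_v\partial=\mathrm{id}$. Order $V$, and for $\sigma=(v_0<\dots<v_m)$ put $J_\sigma=\mathsf C_{v_0}\cdots\mathsf C_{v_m}$. Then
$$\partial J_\sigma=\sum_i(-1)^iJ_{\sigma\setminus v_i}+(-1)^{m+1}J_\sigma\partial .$$
The current $\operatorname{Aff}\sigma:=J_\sigma1$ is the affine simplex spanned by the points $F(x_{v_i})$.

Put
$$A_mZ=\sum_{\dim\sigma=m}J_\sigma F_\#Z_\sigma,\qquad B_m=\sum_{\dim\sigma=m}J_\sigma F_\#(Z\frown\delta\sigma^*),\qquad B_{-1}=F_\#S.$$
By Lemma 3.1,
$$\partial A_mZ=B_{m-1}+B_m-A_m\partial Z\quad(m<k),\qquad \partial A_kZ=B_{k-1}+(-1)^{k+1}\operatorname{Aff}PZ.$$
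With $A=\sum_m(-1)^mA_m$, these identities telescope to
$$F_\#S-\operatorname{Aff}PZ=\partial AZ+A\partial Z.$$
Each of the $m+1$ cones in $J_\sigma$ multiplies mass by at most $Cr_v$, and $r_v\le Cu$ for every vertex that occurs. So (3.2) gives $\mathbb E\,\mathbf M(AZ)\le Cu\,\mathbf M(S)$, and likewise for $\partial Z$.

Next define inductively
$$G\sigma=\mathsf C_{v_0}\big(F_\#\Phi\sigma-\operatorname{Aff}\sigma-G\partial\sigma\big).$$
The expression in parentheses is a cycle. For vertices this uses $(\Phi v)(1)=1$. Hence $F_\#\Phi-\operatorname{Aff}=\partial G+G\partial$. By (4.2) and induction, $\mathbb E\,\mathbf M(G\sigma)\le Cr_v^{\dim\sigma+1}$. Independence and (3.2) give $\mathbb E\,\mathbf M(GPZ)\le Cu\,\mathbf M(S)$, and likewise for $\partial Z$.

Altogether,
$$F_\#(R_uS-S)=\partial(GPZ-AZ)+GP\partial Z-A\partial Z.$$
Evaluate this on $y_0\,dy_1\wedge\dots\wedge dy_k$. All the currents lie in the convex hull of $F(X)$, where this form and its differential are bounded. ∎

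*Proof of Theorem 5.1.* The bounds for $R$ and $\bar R$ follow from (5.1).

Let $Z_{a,b}$ be the push-forward of $[a,b]\times S$ under $(u,x)\mapsto\gamma_u(x)$. The product formula gives
$$\|Z_{a,b}\|\le(k+1)\,(\|S\|\otimes dt)\llcorner\{as(x)\le t\le bs(x)\}.$$
Put $H_uS=\Phi PZ_{u,1}$. Since $\Phi P$ is a chain map,
$$\partial H_uS+H_u\partial S=RS-R_uS.$$
By (5.1), $\mathbb E\,\mathbf M(H_{u/2}S-H_uS)\le Cu\,\mathbf M(S)$. So along $u=2^{-i}$, the currents $H_uS$ almost surely converge in mass to a current $HS$. The bound for $H$ follows from (5.1) and $\int_d^\infty t^{-n}dt\le d^{1-n}$. The statement on supports follows from (4.2).

By Lemma 5.2, (5.2) holds almost surely on a countable family of test forms, which we choose uniformly dense among those with any given integer Lipschitz bound. By continuity of currents it then holds on all test forms. In particular $HS$ is normal. If $S$ is integral, then $HS$ is also a mass limit of integral currents, and is therefore integral. ∎

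### Proof of Theorem A

*Part 2.* Take $U=X$ and the constant gauge $s=C_1\mathbf M(S)^{1/k}$. By (3.2), the expected sum of the absolute values of the coefficients of $P\gamma_\#S$ is at most $Cs^{-k}\mathbf M(S)$. This is at most $\frac12$ if $C_1$ is large. The coefficients are integers, so $P\gamma_\#S=0$ with probability at least $\frac12$. On this event $S=\partial(-HS)$. By (5.3), the conditional expectation of $\mathbf M(HS)$ is at most $Cs\,\mathbf M(S)$.

*Part 3.* Take $U=X$ and $s=C_1r$. At most $C$ of the functions $\varphi_v$ are nonzero on $B(x,r)\times\{s\}$, and each oscillates there by at most $C/C_1$. If $C_1$ is large, then with probability at least $\frac12$ the corresponding numbers $\varphi_v(x,s)+\xi_v$ differ pairwise by more than twice this oscillation.

On this event one vertex is the strict maximizer on the whole set, so $P\gamma_\#S=0$. Let $W$ be $-HS$ conditioned on this event, and apply (5.3).

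*Part 1.* Both groups vanish for $k>n$, so let $k\le n$. Given a gauge, put $\chi=\bar\varphi\circ\gamma$, and let $K_U$ be the smallest subcomplex containing $\chi(U)$. The map $\chi\colon U\to|K_U|$ is proper. The currents $\Phi\sigma$, $\sigma\in K_U$, form a locally finite family with compact supports in $U$. By Lemma 3.2 and (2.3),
$$[P\gamma_\#S]=\chi_*[S]\quad\text{in the homology of }K_U.\tag{5.4}$$

If $[S]=0$, then $P\gamma_\#S$ bounds in $K_U$. So $RS$ bounds in $U$, and by (5.2) so does $S$. This proves injectivity.

For surjectivity, choose $s$ small and $\psi$ close to $h$, both in the sense of a sufficiently small positive function on $U$. There is then a locally Lipschitz map $e\colon|K_U|\to h(U)$ that sends $v$ to $h(x_v)$ and each simplex into a small ball, and $e\circ\chi$ is homotopic to $h$.

The chain maps $\psi_\#\Phi$ and $e_\#$ both send vertices to $0$-currents of total weight $1$. Both send $\sigma$ to a current supported near $h(x_v)$. Coning inductively in small convex balls of $h(U)$, as in the construction of $G$ above, shows that they are chain homotopic. Consequently, if a simplicial cycle $z$ represents $\chi_*a$, then
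$$[\Phi z]=h_*^{-1}e_*\chi_*a=a.\qquad∎$$

We record two further consequences. First, for almost every $\xi'$, a given locally normal cycle $Z$ in $U$ satisfies
$$\bar RZ(\kappa)=Z(\kappa)\quad\text{for all closed }\kappa\text{ such that }Z\text{ or }\kappa\text{ has compact support.}\tag{5.5}$$
For compactly supported $Z$, average (5.2) over $\xi$. In general, apply (5.2) to $Z\llcorner g_i$, where the $g_i$ are cutoffs exhausting $U$. For large $i$, the term $H\partial(Z\llcorner g_i)$ is supported away from $\operatorname{spt}\kappa$.

Second, in real Borel–Moore homology,
$$[Z]=0\iff Z(\kappa)=0\text{ for all closed compactly supported }\kappa.\tag{5.6}$$
If $[Z]=0$, then $\bar P\gamma_\#Z$ bounds a locally finite chain in $K_U$, by Lemma 3.2 and (2.3). So $\bar RZ$ is a boundary, and (5.5) applies. The converse is de Rham duality on $h(U)$, applied to forms pulled back by $\psi$.

## 6. Duality of moduli

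### A pointwise norm on forms

The space $X$ is rectifiable and $\mu$ is doubling. Rademacher's theorem in bi-Lipschitz charts therefore gives every Lipschitz function $f$ a differential $df(x)$ at almost every $x$. It satisfies
$$f(y)-f(x)=df(x)\cdot(\zeta(y)-\zeta(x))+o(d(x,y)),$$
where $\zeta\colon X\to\mathbb R^n$ is a Lipschitz extension of the chart at $x$. Since $T$ is rectifiable, there is a measurable $n$-vector field $\tau$ with $T(\omega)=\int\langle\omega,\tau\rangle\,d\mu$.

Fix a countable uniformly dense family $\mathcal F=-\mathcal F$ of $1$-Lipschitz functions on $X$. For $f=(f_1,\dots,f_j)\in\mathcal F^j$, write $df=df_1\wedge\dots\wedge df_j$. The minimality of the mass measure and the continuity of $T$ give
$$\sup_{f\in\mathcal F^n}\langle df,\tau\rangle=1\quad\text{almost everywhere.}$$
For a $j$-covector $\omega$ at $x$, with $j\ge1$, define
$$|\omega|=\inf\Big\{\sum_ia_i:\ \omega=\sum_ia_i\,df^i(x),\ a_i\ge0,\ f^i\in\mathcal F^j\Big\}.$$

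Put $b=\binom nk$. For a $k$-covector $\omega$ and $(n-k)$-covectors $\eta$,
$$|\langle\eta\wedge\omega,\tau\rangle|\le|\eta|\,|\omega|,\qquad |\omega|\le b\sup_{|\eta|\le1}\langle\eta\wedge\omega,\tau\rangle.\tag{6.1}$$
The first inequality is immediate. For the second, choose $f\in\mathcal F^n$ with $\langle df,\tau\rangle>1-\delta$ and expand $\omega=\sum_Ia_I\,df_I$. Pairing with $\pm df_{I^c}$ bounds each of the $b$ numbers $(1-\delta)|a_I|$ by the supremum.

We also have $\|T\llcorner\theta\|\le|\theta|\mu$. By (6.1), $|df_1\wedge\dots\wedge df_j|\le C\prod\operatorname{Lip}(f_i)$ for arbitrary Lipschitz $f_i$.

**Lemma 6.1.** *Let $\theta$ be a Lipschitz form of positive degree in $U$.*

(a) *There is a Borel version of $|\theta|$ such that $|S(\theta)|\le\int|\theta|\,d\|S\|$ for every locally rectifiable current $S$, provided $S$ or $\theta$ has compact support.*

(b) *Let $\rho\ge0$ be locally integrable and let $\delta>0$. There is a locally finite sum $\theta_1=\sum_ig_i\,df^i$, with $g_i\ge0$ Lipschitz and compactly supported in $U$ and with the components of $f^i$ in $\mathcal F$, such that*
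$$\int\rho\sum_ig_i\,d\mu\le\int\rho|\theta|\,d\mu+\delta,\qquad \int\rho\,|\theta-\theta_1|\,d\mu\le\delta.$$
*The sum is finite if $\theta$ has compact support.*

*Proof.* Discard a Borel null set $E$ outside which the preceding facts hold and all the countably many functions involved are differentiable. In the definition of $|\theta|$, it suffices to use linearly independent terms. There are countably many choices of such terms. So for each $\delta'>0$ we can write $\theta=\sum a_i\,df^i$ at every point outside $E$, with Borel coefficients $a_i\ge0$ and $\sum a_i\le(1+\delta')|\theta|$.

For (a), set $|\theta|=\infty$ on $E$. We may then assume $\|S\|(E)=0$. The chain rule along the Lipschitz parametrizations of $S$ gives $S(\theta)=\sum S(a_i\,df^i)$. This is bounded in absolute value by $(1+\delta')\int|\theta|\,d\|S\|$.

For (b), a Lipschitz partition of unity reduces the claim to compactly supported $\theta$. Truncate the series $\sum a_i\,df^i$, and approximate each remaining $a_i$ in $L^1(\rho\mu)$ by nonnegative Lipschitz functions supported near $\operatorname{spt}\theta$. ∎

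The same argument shows that compactly supported Lipschitz forms are dense in the $L^p$ forms, for $p<\infty$.

### From closed forms to surfaces

The following lemma loses no constant. This is why the constants in Theorem B are independent of $X$.

**Lemma 6.2.** *Let $\theta$ be a closed Lipschitz $(n-j)$-form in $U$, with $1\le j\le n-1$. Let $\rho\ge0$ be Borel and locally integrable, and let $\delta>0$. There is a real $j$-cycle $\Sigma$ in $U$ with*
$$\int\rho\,d\|\Sigma\|\le\int\rho|\theta|\,d\mu+\delta,$$
*and with $\Sigma(\kappa)=\int\theta\wedge\kappa$ for every closed $\kappa$ such that $\theta$ or $\kappa$ has compact support.*

*If $\theta$ has compact support, then $\Sigma$ is a finite real combination of compactly supported integral cycles $S$, each with $\int\rho\,d\|S\|<\infty$.*

*Proof.* Take $\theta_1=\sum g_i\,df^i$ from Lemma 6.1(b). Put $Z=T\llcorner\theta$ and $Z_i=T\llcorner g_i\,df^i$. Define the random integral current
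$$S_i=\langle T\llcorner\{g_i>\ell\},\,f^i,\,y\rangle,$$
where $(\ell,y)$ is uniform in the product of $(0,\max g_i)$ and a cube containing $f^i(X)$. If $m_i$ is the volume of this product, then (2.1) and (2.2) give
$$m_i\,\mathbb ES_i=Z_i,\qquad m_i\,\mathbb E\|S_i\|\le g_i\mu,\qquad m_i\,\mathbb E\|\partial S_i\|\le\operatorname{Lip}(g_i)\,\mu\llcorner\operatorname{spt}g_i.$$

The functions $w=\sum_i\operatorname{Lip}(g_i)1_{\operatorname{spt}g_i}$ and $|\theta-\theta_1|$ are locally essentially bounded. For any gauge and any $g\ge0$, the value $\mathcal A(g\mu)(x)$ is at most $C$ times the average of $g$ over $B(x,2s(x))$. The value $\mathcal I(g\mu)(x)$ is at most $Cs(x)$ times the supremum of $g$ on that ball.

Apply Lebesgue differentiation and dominated convergence on each member of a locally finite cover of $U$ by compact sets. This lets us choose $s$ so small that
$$\int\rho\,\mathcal A(|\theta-\theta_1|\mu)\,d\mu\le C\delta,\qquad \int\rho\,\mathcal I(w\mu)\,d\mu\le\delta.$$

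For each $i$, take $N_i$ independent samples of the pair $(S_i,\xi)$. Use a single independent $\Phi$ for all samples. Let $\operatorname{Av}_i$ denote $m_i$ times the average over these samples, and put
$$\Sigma=\bar RZ-\sum_i\operatorname{Av}_i(\partial HS_i).$$
This is a real cycle, and it has the required values on closed forms by (5.5). By (5.2),
$$\Sigma=\sum_i\operatorname{Av}_iS_i+\bar R\big(T\llcorner(\theta-\theta_1)\big)+\sum_i\operatorname{Av}_i(H\partial S_i)+\sum_i\Phi\big(\bar P\gamma_\#Z_i-\operatorname{Av}_i(P\gamma_\#S_i)\big).$$

Call $\int\rho\,d\|\cdot\|$ the $\rho$-mass. The expected $\rho$-mass of the first term is at most $\int\rho|\theta|\,d\mu+\delta$. By (5.3), those of the second and third terms are at most $C\delta$.

In the last term, $m_iP\gamma_\#S_i$ is an integrable random vector in a fixed finite-dimensional space of chains. Its mean is $\bar P\gamma_\#Z_i$, and it is independent of $\Phi$. Each $\Phi\sigma$ has finite expected $\rho$-mass. By the law of large numbers in $L^1$, we can choose $N_i$ so that the $i$-th summand has expected $\rho$-mass at most $2^{-i}\delta$.

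Some realization therefore has $\rho$-mass at most $\int\rho|\theta|\,d\mu+C\delta$. This suffices, since $\delta$ is arbitrary.

If $\theta$ has compact support, all sums are finite. The cycle $\bar P\gamma_\#Z$ is a real combination of integer cycles $z$ of $K_U$. Almost surely, the integral cycles $\Phi z$ and $\partial HS_i=RS_i-S_i-H\partial S_i$ have finite $\rho$-mass. This proves the last statement. ∎

### Smoothing of forms

Let $\mathcal C$ be the space of closed Lipschitz $(n-k)$-forms with compact support in $U$. Let $\mathcal E$ be the convex set of Lipschitz $k$-forms in $U$ that agree with $\omega_0$ on all compactly supported normal cycles. Forms in $\mathcal E$ are closed.

**Lemma 6.3.** *Let $\omega$ be an $L^p$ form of degree $k$ on $U$ such that $\int\eta\wedge\omega=\int\eta\wedge\omega_0$ for all $\eta\in\mathcal C$. Then $\omega$ is an $L^p$ limit of forms in $\mathcal E$.*

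*Proof.* For a cochain $a$, write $\Omega(a)=\sum a(\sigma)\Omega_\sigma$. By the chain rule, $\Omega(D\sigma)$ is a finite sum of Lipschitz functions times wedge products of $dt$ and the differentials of the functions $d(\cdot,x_w)$.

For a $k$-simplex $\sigma$, integrate the coefficient of $dt$ over $t$. This gives a Lipschitz $(n-k)$-form $\eta_\sigma$ on $X$, supported in $B(x_v,C_0r_v)$, such that
$$Z(\eta_\sigma)=\big((0,2)\times Z\big)(\Omega(D\sigma))\ \text{ for normal }Z,\qquad \mathbb E\,\Phi\sigma=T\llcorner\eta_\sigma,\qquad |\eta_\sigma|\le Cr_v^{k-n}.$$
If $z=\sum z_\sigma\sigma$ is a cycle, then $Dz$ is a cocycle. Since $\bar P$ is a chain map, $\Omega(Dz)$ is closed. The first identity then shows that $\sum z_\sigma\eta_\sigma$ is closed.

Fix a gauge. For $0<u\le1$ define the Lipschitz form
$$\omega^u=\sum_\sigma\Big(\int\eta_\sigma\wedge\omega\Big)\,\gamma_u^*\Omega_\sigma,$$
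where the sum is over the $k$-simplices for which $\operatorname{spt}\Omega_\sigma$ meets $\gamma_u(U)$.

Let $S$ be a compactly supported normal cycle in $U$. Then $\eta_S=\sum S(\gamma_u^*\Omega_\sigma)\,\eta_\sigma$ belongs to $\mathcal C$, and $T\llcorner\eta_S=\mathbb ER_uS$. Using (5.2) for the gauge $us$, we get
$$S(\omega^u)=\int\eta_S\wedge\omega=\int\eta_S\wedge\omega_0=\mathbb E\,R_uS(\omega_0)=S(\omega_0).$$
Thus $\omega^u\in\mathcal E$.

The size and support bounds give $|\omega^u|\le C\mathcal M(|\omega|1_U)$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. So the linear operators $\omega\mapsto\omega^u$ are uniformly bounded on $L^p$.

For compactly supported Lipschitz forms $\eta$ and $\kappa$, Lemma 5.2 gives
$$\int\eta\wedge\kappa^u=\mathbb E\,R_u(T\llcorner\eta)(\kappa)\longrightarrow\int\eta\wedge\kappa\qquad(u\to0).$$
By density and (6.1), $\omega^u\to\omega$ weakly in $L^p$. Mazur's lemma completes the proof. ∎

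### Proof of Theorem B

Put
$$\mathcal N=\sup\Big\{\int\eta\wedge\omega_0:\ \eta\in\mathcal C,\ \|\eta\|_q\le1\Big\}.$$
Since $\alpha\ne0$, Theorem A gives an integral cycle $S$ with $S(\omega_0)\neq0$. The form $\eta_S$ above then shows that $\mathcal N>0$. We prove
$$\mathcal N\le\big(\operatorname{Mod}_p\Gamma(\alpha)\big)^{1/p}\le b\,\mathcal N,\qquad \frac1{b\,\mathcal N}\le\big(\operatorname{Mod}_q\Gamma^*(\alpha)\big)^{1/q}\le\frac1{\mathcal N}.\tag{6.2}$$
These four inequalities imply the theorem, including the case $\mathcal N=\infty$.

*First inequality.* Let $\rho\in L^p$ be admissible for $\Gamma(\alpha)$. Then $|S(\omega_0)|\le\int\rho\,d\|S\|$ for all compactly supported integral cycles $S$. By homogeneity this holds for their rational combinations. By continuity it holds for real combinations of cycles of finite $\rho$-mass. Lemma 6.2 therefore gives, for $\eta\in\mathcal C$,
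$$\int\eta\wedge\omega_0\le\int\rho|\eta|\,d\mu\le\|\rho\|_p\|\eta\|_q.$$

*Fourth inequality.* Let $\eta\in\mathcal C$ satisfy $\int\eta\wedge\omega_0=1$. By (5.6), every $\Sigma\in\Gamma^*(\alpha)$ satisfies $|\Sigma(\eta)|=1$. By Lemma 6.1(a), $|\eta|$ is admissible for $\Gamma^*(\alpha)$. Now minimize over $\eta$.

*Second and third inequalities.* We may assume $\mathcal N<\infty$. The Hahn–Banach theorem and (6.1) give a form $\omega$ as in Lemma 6.3 with $\|\omega\|_p\le b\mathcal N$. Hence
$$\inf_{\kappa\in\mathcal E}\|\kappa\|_p\le b\,\mathcal N.$$
For $\kappa\in\mathcal E$, the function $|\kappa|$ is admissible for $\Gamma(\alpha)$ by Lemma 6.1(a). This gives the second inequality.

Finally, let $\rho\in L^q$ be admissible for $\Gamma^*(\alpha)$, and apply Lemma 6.2 to $\theta=\kappa\in\mathcal E$. For $\eta\in\mathcal C$, the current $T\llcorner\eta$ is a compactly supported cycle, so
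$$\Sigma(\eta)=\int\kappa\wedge\eta=\int\omega_0\wedge\eta.$$
By (5.6), $\Sigma\in\Gamma^*(\alpha)$. Hence $1\le\|\rho\|_q\|\kappa\|_p+\delta$ for every $\delta>0$. This gives the third inequality. ∎

## 7. Proof of Theorem C

Let $w\colon H_k(fU;\mathbb Z)\to[0,\infty)$ be any function. Suppose that $\rho'\ge0$ satisfies $\int\rho'\,d\|S'\|\ge w([S'])$ for all compactly supported integral $k$-cycles $S'$ in $fU$. We construct $\rho$ on $U$ such that
$$\int\rho\,d\|S\|\ge w(f_*[S])\ \text{ for all such cycles }S\text{ in }U,\qquad \|\rho\|_{n/k}\le C\|\rho'\|_{n/k}.$$
The theorem follows by taking $w=1_{\{f_*a\}}$ or $w=|\langle\alpha,\cdot\rangle|$, and then exchanging $f$ and $f^{-1}$. We extend $\rho'$ by zero, write $\mu'$ for the measure on $X'$, and allow constants to depend on $X'$ and the distortion function.

Choose a small gauge. For vertices $v$ of $K_U$, put $B_v=B(x_v,t_v)$ and $r'_v=\operatorname{diam}f(B_v)$. The balls $B_v$ have bounded overlap, since $s\asymp t_v$ on $B_v$. By quasisymmetry, $r'_v\asymp r'_{v'}$ for adjacent vertices $v,v'$, and $f(B_v)$ contains a ball of radius $cr_v'$.

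We define a random chain map $\Psi$ on the $k$-skeleton of $K_U$, independent of $P$. Let $\Psi v$ be the Dirac mass at a $\mu'$-uniform point of $f(B_v)$. Inductively, let $\Psi\sigma$ be the random filling of $\Psi\partial\sigma$ given by Theorem A(3) in $X'$.

The integral of $d(x,\cdot)^{1-n}$ over a ball of radius $r$ is at most $Cr$. So by induction, for $j$-simplices $\sigma$,
$$\mathbb E\|\Psi\sigma\|\le C(r_v')^{j-n}\,\mu'\llcorner B(f(x_v),Cr'_v).$$
If the gauge is small, these currents lie in $fU$. The argument for surjectivity in Theorem A applies to $\Psi$, with $f(x_v)$ in place of $x_v$. Together with (5.4), it gives $[\Psi P\gamma_\#S]=f_*[S]$ almost surely.

For $k$-simplices put $e_\sigma=\mathbb E\int\rho'\,d\|\Psi\sigma\|$. By (3.2),
$$w(f_*[S])\le\mathbb E\int\rho'\,d\|\Psi P\gamma_\#S\|\le\int\rho\,d\|S\|,\qquad\text{where }\rho=C\sum_\sigma e_\sigma t_v^{-k}1_{B_v}.$$
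Also $e_\sigma\le C(r_v')^k\inf_{f(B_v)}\mathcal M\rho'$. By bounded overlap and the maximal theorem,
$$\int\rho^{n/k}\,d\mu\le C\sum_\sigma e_\sigma^{n/k}\le C\sum_v\int_{f(B_v)}(\mathcal M\rho')^{n/k}\,d\mu'\le C\int(\rho')^{n/k}\,d\mu'.\qquad∎$$

## 8. Proof of Theorem D

This section is independent of the others. The idea is that a cycle representing twice one generator can be disjoint from a cycle representing the other generator modulo $2$.

Put $l=n-k\ge2$. Write points of $\mathbb R^n$ as $(x,y)$, with $x=(x_1,x')\in\mathbb C\times\mathbb R^{k-2}$ and $y=(y_1,y')\in\mathbb C\times\mathbb R^{l-2}$. Let
$$Q_0=\{|x|\le1,\ |y|\le1\},\qquad A_0=Q_0\cap\{|x|=1\},\qquad B_0=Q_0\cap\{|y|=1\}.$$
This triple is the image of the standard one under a bi-Lipschitz homeomorphism of $\mathbb R^n$. Consider the properly embedded smooth submanifolds
$$E=\{x_1=4y_1^2,\ y'=0\},\qquad F=\{x=(-\tfrac12e^{2i\theta},0),\ y_1=te^{i\theta}:\ \theta,t\in\mathbb R\}.$$

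- The manifold $E$ is oriented and $k$-dimensional, and it misses $B_0$. Its intersection number with the discs $\{x\}\times\{|y|\le1\}$, $|x|<1$, is $\pm2$.
- The manifold $F$ is the product of an open Möbius band and $\mathbb R^{l-2}$, and it misses $A_0$. Its intersection number modulo $2$ with the discs $\{|x|\le1\}\times\{y\}$, $|y|<1$, is $1$.
- The two are disjoint, because $-\frac12e^{2i\theta}\neq4t^2e^{2i\theta}$.

Let $W$ be the interior of $2Q_0$. The sets $E\cap W$ and $F\cap W$ are connected and are not contained in $Q_0$. Let $O_E$ and $O_F$ be their $\delta_0$-neighborhoods in $W$. For small $\delta_0$ these are disjoint connected open sets, with $O_E\cap B_0=\emptyset$ and $O_F\cap A_0=\emptyset$. By compactness there is $\delta_1\in(0,1)$ such that
$$(E+z)\cap W\subset O_E,\qquad (F+z)\cap W\subset O_F\qquad\text{for }|z|<\delta_1.$$

**The cube.** Let $\epsilon>0$. Choose finitely many disjoint closed balls in $O_E$ that cover all but $\epsilon$ of its volume. Since $O_E$ is connected, a smooth isotopy with compact support in $O_E$ shrinks these balls and moves them into $O_E\setminus Q_0$. Do the same in $O_F$. Let $g$ be the inverse of the resulting diffeomorphism of $\mathbb R^n$, and put $(Q,A,B)=g(Q_0,A_0,B_0)$. Then $Q\subset W$, and
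$$|Q\cap O_E|\le\epsilon,\qquad |Q\cap O_F|\le\epsilon.$$

**Intersections.** Let $|z|<\delta_1$. The manifold $g^{-1}(E+z)$ is obtained from $E$ by a proper isotopy that avoids $B_0$. The manifold $g^{-1}(F+z)$ is obtained from $F$ by one that avoids $A_0$. So the intersection numbers above are unchanged.

Intersection with $F+z$ therefore defines a homomorphism $H_k(Q,A)\to\mathbb Z/2$ that is nonzero on the generators. Hence every $S\in\Gamma_A$ meets $F+z$, necessarily inside $O_F$.

For almost every $z$, the manifold $E+z$ is transverse to $A\setminus B$. Then $(E+z)\cap Q$ is a smooth relative cycle of $(Q,A)$ representing twice a generator. Hence every $S^*\in\Gamma_A^*$ meets $E+z$ inside $O_E$, for almost every such $z$.

**Admissible functions.** Let $S\in\Gamma_A$. We have shown that the difference set $(S\cap O_F)-(F\cap3Q_0)$ contains the ball $\{|z|<\delta_1\}$. For $r\le1$, the $r$-neighborhood of $F\cap3Q_0$ has volume at most $Cr^k$. Covering $S\cap O_F$ by small sets, we conclude that
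$$\mathcal H^k(S\cap O_F)\ge c_0,$$
where $c_0>0$ is independent of $S$ and $\epsilon$. In the same way, after decreasing $c_0$, we have $\mathcal H^l(S^*\cap O_E)\ge c_0$ for all $S^*\in\Gamma_A^*$.

Thus $c_0^{-1}1_{Q\cap O_F}$ is admissible for $\Gamma_A$, and $c_0^{-1}1_{Q\cap O_E}$ is admissible for $\Gamma_A^*$. Therefore
$$\operatorname{mod}_p\Gamma_A\le c_0^{-p}\epsilon,\qquad \operatorname{mod}_q\Gamma_B\le\operatorname{mod}_q\Gamma_A^*\le c_0^{-q}\epsilon.$$
Since $\epsilon$ is arbitrary, the theorem follows. ∎
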